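# Long-range percolation below the upper critical dimension without the correlation length hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hutchcroft determined the critical volume tail and $k$-point functions of long-range percolation on $\mathbb Z^d$ with $d<3\alpha$, assuming a correlation length condition (CL). In this regime (CL) was known only for $\alpha<1$, which forces $d\le2$. We prove (CL) in dimensions $3,4,5$ for an interval of $\alpha>d/3$, obtaining non-mean-field exponents there unconditionally. We also prove the upper bound $\mathbb P_{\beta_c}(|K|\ge n)\le Cn^{-(d-\alpha)/(d+\alpha)}$ in every dimension and for all $d/3<\alpha<d$. The matching lower bound holds if and only if Sak's prediction holds on average.

## 1. Introduction

### 1.1 Setting

Fix a norm on $\mathbb R^d$ whose unit ball has volume one, and let $B_r=\{x\in\mathbb Z^d:\|x\|\le r\}$. Given a symmetric summable kernel $J$, the measure $\mathbb P_\beta$ opens each edge $\{x,y\}$ independently with probability $1-e^{-\beta J(x-y)}$. We call $\beta J$ the *weight* of the edge. Let $\beta_c$ be the critical point, $K_x$ the cluster of $x$, and $K=K_0$. The symbols $\preceq,\succeq,\asymp$ denote bounds up to positive constants. Put
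$$d_f=\frac{d+\alpha}2,\qquad b=\frac{d-\alpha}{d+\alpha}.$$

Let $L:(0,\infty)\to(0,\infty)$ be continuous, with $L(u)\to1$ as $u\to\infty$ and $\int_1^\infty|L(u)-1|\,du/u<\infty$. Define a kernel and its cut-off by
$$J_\alpha(x)=\int_{\|x\|}^\infty L(u)u^{-d-\alpha-1}du,\qquad J_{\alpha,r}(x)=\int_{\|x\|\wedge r}^{r}L(u)u^{-d-\alpha-1}du .$$
The choice $L\equiv1$ gives the standard kernel, proportional to $\|x\|^{-d-\alpha}$. Let $\mathbb P_{\beta,r}$ have weights $\beta J_{\alpha,r}$. The condition of [II] is
$$\sum_x\|x\|^p\,\mathbb P_{\beta_c,r}(0\leftrightarrow x)\le C_p\,r^p\,\mathbb E_{\beta_c,r}|K|\qquad\text{for all }p>0,\ r\ge1. \tag{CL}$$

### 1.2 Best previous results

The main result of Hutchcroft [II, Theorems II.1.7, II.1.10, II.1.11] is the following. If $d<3\alpha$ and $J_\alpha$ satisfies (CL), then
$$\mathbb P_{\beta_c}(|K|\ge n)\asymp n^{-b},\qquad \mathbb E_{\beta_c}|K\cap B_r|^p\asymp_p r^{\alpha+(p-1)d_f},\tag{1.1}$$
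$$\mathbb P_{\beta_c}(x\leftrightarrow y)\asymp\|x-y\|^{\alpha-d},\qquad \mathbb P_{\beta_c}(x_1,\dots,x_k\text{ connected})\asymp_k S(x_1,\dots,x_k)^{-(d-\alpha)/2}.\tag{1.2}$$
Here $S$ is an explicit Möbius-covariant function defined in [II]. The estimates (1.1) are also proved there under a weaker condition (wCL) on the cut-off model.

For $d<3\alpha$, these conditions were verified only when $\alpha<1$. So (1.1) and (1.2) were known for $d=1$, $\frac13<\alpha<1$ and for $d=2$, $\frac23<\alpha<1$. They were not known for any $\alpha>d/3$ with $d\ge3$.

For the other values of $\alpha\in(d/3,d)$, the best upper bound on the volume tail that I know of is $Cn^{-(d-\alpha)/(2d)}$ [H22, Corollary 1.4]. Unconditional lower bounds are due to Bäumler and Berger [BB].

### 1.3 New results

**Theorem A.** *Let $d\in\{3,4,5\}$, and fix the norm and $L$. There is $\varepsilon>0$ such that $J_\alpha$ satisfies (CL) for every $\alpha\in(d/3,d/3+\varepsilon)$. Hence (1.1) and (1.2) hold unconditionally for these $\alpha$. In particular, the volume exponent is $\delta=(d+\alpha)/(d-\alpha)>2$.*

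To my knowledge, this is the first determination of a non-mean-field exponent for independent percolation on $\mathbb Z^d$ with $d\ge3$. For long-range $O(n)$ models, results just below the upper critical dimension are due to Slade [S] and to Lohmann, Slade and Wallace [LSW].

The next two theorems hold in every dimension and need no regularity of the kernel. They assume only
$$d/3<\alpha<d,\qquad J\text{ symmetric and summable},\qquad J(x)\ge c\|x\|^{-d-\alpha}\quad(x\ne0).\tag{1.3}$$

**Theorem B.** *Under (1.3), $\mathbb P_{\beta_c}(|K|\ge n)\le Cn^{-(d-\alpha)/(d+\alpha)}$ for all $n\ge1$.*

**Theorem C.** *Under (1.3), the following are equivalent.*

- (a) $\mathbb E_{\beta_c}|K\cap B_r|\succeq r^\alpha$ for $r\ge1$.
- (b) $\mathbb P_{\beta_c}(|K|\ge n)\asymp n^{-(d-\alpha)/(d+\alpha)}$ for $n\ge1$.
- (c) $\mathbb E_{\beta_c}|K\cap B_r|^p\asymp_p r^{\alpha+(p-1)d_f}$ for $r\ge1$ and all integers $p\ge1$.
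- (d) $\mathbb P_{\beta_c}(0\leftrightarrow x)\succeq\|x\|^{\alpha-d}$ for $x\ne0$.

Condition (a) is the averaged form of Sak's prediction [Sak]. Theorem C therefore replaces the hypothesis for (1.1) by one that is necessary and sufficient.

**Corollary D.** *If $d=2$ and $J(x)\asymp\|x\|^{-3}$, so that $\alpha=1$, then $\delta=3$. More precisely, for $n\ge2$,*
$$n^{-1/3}(\log n)^{-5/2}\preceq\mathbb P_{\beta_c}(|K|\ge n)\preceq n^{-1/3}.$$

The $\varepsilon$ in Theorem A is not explicit, and we do not prove (CL) up to the conjectured crossover value of $\alpha$. Theorem C does not give the pointwise upper bounds in (1.2).

### 1.4 Quoted results

We use Harris's inequality and the following facts from [AN, AB]:

- $\mathbb E_\beta|K|<\infty$ if and only if $\beta<\beta_c$.
- $1/\mathbb E|K|$ is continuous in the weights, with $1/\infty=0$.
- A bound on $\mathbb E|K|$ gives a uniform exponential tail for $|K|$.

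We also use Russo's formula in the following form. Suppose the weights have derivative $W(x-y)$ in a parameter $t$, and $\mathbb E|K|<\infty$. If $\Psi$ depends on the vertex sets of finitely many clusters $K_x$, and grows at most polynomially in their sizes, then
$$\frac d{dt}\mathbb E\Psi=\frac12\,\mathbb E\sum_{A\ne B}\ \sum_{u\in A,\,v\in B}W(u-v)\,\big[\Psi(A,B\text{ merged})-\Psi\big].\tag{R}$$
The outer sum is over ordered pairs of distinct clusters. The value $W(0)$ plays no role.

Besides the implication from (CL) to (1.1)–(1.2), we quote two results on long-range percolation.

**(F1)** Under (1.3), $\mathbb E_{\beta_c}|K\cap B_r|^p\le C_p r^{\alpha+(p-1)d_f}$ for all $r\ge1$ and integers $p\ge1$.

The case $p=1$ is [H22, Theorem 1.1]. For larger $p$, let $M$ be the least $n$ with $\mathbb P(\max_x|K_x\cap B_r|\ge n)\le1/e$. Universal tightness [H21, Theorem 2.2] gives $\mathbb E|K\cap B_r|^p\le C_pM^{p-1}\mathbb E|K\cap B_r|$. Counting connected pairs gives $(M-1)^2\le e|B_r|\,\mathbb E|K\cap B_{2r}|$, so $M\preceq r^{d_f}$.

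**(F2)** If $d=3\alpha<6$, then $J_\alpha$ satisfies (CL), and for $r\ge2$ and integers $p\ge1$,
$$\mathbb E_{\beta_c,r}|K|^p\asymp_p r^\alpha\big(r^{2\alpha}(\log r)^{-1/2}\big)^{p-1}.$$
This is proved in [I, III]. It is recorded in [II, Corollary II.1.4, Remark II.1.16, Lemmas II.2.3 and II.6.6].

## 2. A three-cluster inequality

This section proves the correlation inequality behind Theorem A. We first work on a finite weighted graph.

Let $\mathcal S$ be the class of functions $F\ge0$ on vertex sets such that $F(A\cup B)\ge F(A)+F(B)$ for disjoint $A,B$. These functions are increasing. The class is closed under multiplication by non-negative increasing set functions.

For a function $f$ of clusters, viewed as graphs, put
$$X_f=\sum_{A\text{ cluster}}f(A),\qquad \mu(f)=\int f(A)\,\mu(dA)=\mathbb EX_f .$$
Let $\mu_2(F,G)=\mathbb E\sum_{A\ne B}F(A)G(B)$. Define $\mu_3(F,G,H)$ likewise, using three distinct clusters. Set
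$$\mathcal D(F,G)=\mu(F)\mu(G)-\mu_2(F,G).$$

For $F\in\mathcal S$, a vertex set $Z$ and a cluster $A$, let $F^Z(A)$ be the sum of $F$ over the components of the graph $A\setminus Z$. Then $0\le F^Z\le F$. The variable $X_F^Z=\sum_AF^Z(A)$ is increasing in the configuration and decreasing in $Z$. Hence the mean loss
$$\lambda_F(Z)=\mathbb E[X_F-X_F^Z]$$
is non-negative and increasing in $Z$.

Given that $A$ is a cluster, the configuration off $A$ is percolation on the complement of $A$. Thus, for any $f$ and any $G\in\mathcal S$,
$$\operatorname{Cov}(X_f,X_G^Z)=\int f(A)\big[G^Z(A)-\lambda_G(Z\cup A)+\lambda_G(Z)\big]\mu(dA).\tag{2.1}$$
If $f=F\in\mathcal S$, the left side is non-negative by Harris's inequality. Therefore
$$\int F(A)\big[\lambda_G(Z\cup A)-\lambda_G(Z)\big]\mu(dA)\le\mu(FG).\tag{2.2}$$
Taking $Z=\emptyset$ gives the known two-cluster inequality [A, Lemma 4], [I, Lemma I.2.1]:
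$$0\le\mathcal D(F,G)=\mu(F\lambda_G)\le\mu(FG).\tag{2.3}$$

**Proposition 2.1.** *For $F,G,H\in\mathcal S$, the joint third cumulant $\kappa$ of $X_F,X_G,X_H$ satisfies $|\kappa|\le5\mu(FGH)$. Moreover,*
$$\big|\mu_2(F,G)\mu(H)-\mu_3(F,G,H)-\mu(F)\mathcal D(G,H)-\mu(G)\mathcal D(F,H)\big|\le7\mu(FGH).\tag{2.4}$$

*Proof.* Put $M=\mu(FGH)$. By (2.3) and the closure property of $\mathcal S$,
$$\mu(FG\lambda_H)\le M,\qquad \mu(F\lambda_G\lambda_H)\le\mu(F\lambda_GH)\le M.\tag{2.5}$$
Conditioning on the cluster counted by $X_F$ gives
$$\kappa=\int F(A)\Big\{(G-\lambda_G)(A)\,(H-\lambda_H)(A)+\operatorname{Cov}(X_G^A,X_H^A)-\operatorname{Cov}(X_G,X_H)\Big\}\mu(dA).$$
By (2.5), the product term contributes at most $2M$ in absolute value. The covariances contribute $-I_1-I_2$, where
$$I_1=\int F(A)\operatorname{Cov}(X_G-X_G^A,X_H)\,\mu(dA),\qquad I_2=\int F(A)\operatorname{Cov}(X_H-X_H^A,X_G^A)\,\mu(dA).$$

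Let $\Delta_G(A,B)=G(B)-G^A(B)$. This is non-negative and increasing in $A$, and $\int\Delta_G(A,B)\mu(dB)=\lambda_G(A)$. If $\phi\ge0$ is increasing, then $(G\phi)^A(B)\le G^A(B)\phi(B)$. Hence $\Delta_G(A,B)\phi(B)\le\Delta_{G\phi}(A,B)$, and (2.3) gives
$$\iint F(A)\Delta_G(A,B)\phi(B)\,\mu(dA)\mu(dB)\le\mu(F\lambda_{G\phi})\le\mu(FG\phi).\tag{2.6}$$

By (2.1),
$$I_1=\iint F(A)\Delta_G(A,B)\big[H(B)-\lambda_H(B)\big]\mu(dA)\mu(dB).$$
So $|I_1|\le M$ by (2.6) and (2.5). Likewise,
$$I_2=\iint F(A)\Delta_H(A,B)\big[G^A(B)-\lambda_G(A\cup B)+\lambda_G(A)\big]\mu(dA)\mu(dB).$$
The last bracket is at most $G(B)$, and at least
$$-\lambda_G(B)-\big[\lambda_G(A\cup B)-\lambda_G(B)\big].$$
The terms $G(B)$ and $\lambda_G(B)$ each contribute at most $M$, by (2.6) and (2.5). For the remaining term, fix $B$ and apply (2.2) with $Z=B$ to the function $A\mapsto F(A)\Delta_H(A,B)$, which lies in $\mathcal S$. Integrating over $B$ bounds this term by $\mu(FG\lambda_H)\le M$. Thus $|I_2|\le2M$ and $|\kappa|\le5M$.

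Finally, expand $\mathbb E[X_FX_GX_H]$ according to which clusters coincide, and use $\operatorname{Cov}(X_F,X_G)=\mu(FG)-\mathcal D(F,G)$. The expression inside the absolute value in (2.4) then equals
$$-\kappa+M-\mathcal D(FG,H)-\mathcal D(FH,G)-\mathcal D(GH,F).$$
Each $\mathcal D$ term lies in $[0,M]$, which proves (2.4). ∎

For finite non-empty $V$, the function $A\mapsto\mathbf 1(V\subseteq A)$ lies in $\mathcal S$. For such functions, (2.3) and (2.4) pass to $\mathbb Z^d$ by exhaustion. When $\mathbb E|K|<\infty$, summing over additional marked points extends them to the functions $|A|^k\mathbf 1(V\subseteq A)$. These are the only cases used below.

## 3. Proof of Theorem A

We use the cut-off flow of [I]. Its second-order terms at $d=3\alpha$ were computed in [III]. Proposition 2.1 lets us control these terms uniformly in $\alpha$ and $\beta$, and so show that a small coupling stays small when $3\alpha-d$ is small and positive. We then choose $\beta$ by a shooting argument in the style of Bleher and Sinai [BS].

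Throughout this section,
$$\alpha_0=d/3\in[1,5/3],\qquad \eta=1/100,\qquad \alpha\in[\alpha_0,\alpha_0+\eta].$$

### 3.1 Flow equations

All quantities refer to $\mathbb P_{\beta,r}$. A dot denotes differentiation in $t=\log r$. The derivative of the weights is
$$W=\beta L(r)r^{-d-\alpha}\mathbf 1_{B_r},\qquad |W|:=\|W\|_1=\beta\tilde Lr^{-\alpha},\qquad \tilde L=L(r)|B_r|r^{-d}.$$
Fix $r_1\ge2$ such that $|\tilde L-1|\le\eta/4$ and $\frac12\le|B_r|r^{-d}\le2$ for $r\ge r_1$. Define
$$\chi_p=\mathbb E|K|^p,\qquad\chi=\chi_1,\qquad\zeta=\frac{\chi_2}\chi,\qquad M_p=\frac{\chi_p}{\chi\zeta^{p-1}},$$
$$\rho=\frac{\beta\chi}{\alpha r^\alpha},\qquad a=|W|\chi=\alpha\tilde L\rho,\qquad g=\frac{\zeta^2}{\chi r^d\rho^3}.$$
We call $g$ the coupling. Where $\chi<\infty$, the quantities $\chi_p,M_p,\rho,g$ are continuous in $(\alpha,\beta,r)$ and locally Lipschitz in $t$. Differential equations hold almost everywhere, and hence in integrated form.

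Let $1_x(A)=\mathbf 1(x\in A)$ and $F_x^p(A)=1_x(A)|A|^p$. Put
$$U_k(y)=\mu(F_0^k1_y)=\mathbb E\big[|K|^k\mathbf 1(y\in K)\big],\qquad \tau=U_0,\qquad D_{pq}(y)=\mathcal D(F_0^p,F_y^q).$$
These functions are even. Also $D_{pq}=D_{qp}$, $\|U_k\|_1=\chi_{k+1}$, and $0\le D_{pq}\le U_{p+q}$ by (2.3).

By (R) and translation invariance,
$$\begin{aligned}\dot\chi_p&=\sum_{j=1}^p\binom pj\sum_{u,v}W(u-v)\,\mu_2(F_0^{p-j}1_u,F_v^j)\\&=\sum_{j=1}^p\binom pj\sum_yW(y)\big[\chi_{p+1-j}\chi_j-D_{p+1-j,j}(y)\big].\end{aligned}\tag{3.1}$$
In particular $\dot\chi=a(1-\mathcal E_1)\chi$ and $\dot\chi_2=3a(1-\mathcal E_2)\chi_2$, where
$$0\le\mathcal E_1=\frac{\sum_{y\in B_r}D_{11}(y)}{|B_r|\chi^2}\le\frac{\chi_3}{|B_r|\chi^2},\qquad 0\le\mathcal E_2=\frac{\sum_{y\in B_r}D_{21}(y)}{|B_r|\chi\chi_2}\le\frac{\chi_4}{|B_r|\chi\chi_2}.\tag{3.2}$$
It follows that
$$\frac{\dot\zeta}\zeta=a(2+\mathcal E_1-3\mathcal E_2),\qquad\frac{\dot\rho}\rho=\alpha\big[\tilde L\rho(1-\mathcal E_1)-1\big],\qquad\frac{\dot g}g=3\alpha-d-6a(\mathcal E_2-\mathcal E_1).\tag{3.3}$$

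In the rest of this section, **a product of functions on $\mathbb Z^d$ written without arguments means convolution**.

**Lemma 3.1.** *We have $\dot\tau\le W\tau\tau$ pointwise. Moreover,*
$$\dot U_k=\sum_{j=1}^k\binom kj|W|\chi_jU_{k+1-j}+\sum_{j=0}^k\binom kjWU_jU_{k-j}+\mathrm{err}_k,$$
$$\dot D_{pq}=\Sigma_{pq}+\Sigma_{qp}+WU_pU_q+\mathrm{err}_{p+q},$$
*where*
$$\Sigma_{pq}=\sum_{j=1}^p\binom pj\big[WU_{p-j}D_{jq}+|W|\chi_jD_{p+1-j,q}\big],$$
*and each $\mathrm{err}_k$ denotes a function with $\ell^1$ norm at most $C_k\|W\|_\infty\chi_{k+3}$.*

*Proof.* By (R), $\dot U_k(y)$ equals
$$\sum_{u,v}W(u-v)\Big[\sum_{j=1}^k\binom kj\mu_2(F_0^{k-j}1_y1_u,F_v^j)+\sum_{j=0}^k\binom kj\mu_2(F_0^{k-j}1_u,F_y^j1_v)\Big].$$
Replacing each $\mu_2(F,G)$ by $\mu(F)\mu(G)$ gives the stated main terms. By (2.3), each replacement is an increase of at most $\mu(F_0^k1_y1_u1_v)$. The sum of this quantity over $y,u,v$ is $\chi_{k+3}$. This proves the first two claims.

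Next differentiate $D_{pq}(y)=\chi_p\chi_q-\mu_2(F_0^p,F_y^q)$. Three kinds of merger affect the last term.

First, $K_0$ may merge with a cluster other than $K_y$. Together with $\dot\chi_p\chi_q$, this contributes
$$\sum_{j=1}^p\binom pj\sum_{u,v}W(u-v)\big[\mu_2(F,G)\mu(H)-\mu_3(F,G,H)\big],$$
where $F=F_0^{p-j}1_u$, $G=F_v^j$ and $H=F_y^q$. By (2.4), the bracket equals
$$U_{p-j}(u)D_{jq}(y-v)+\chi_j\,\mathcal D(F,H)$$
up to an error of at most $7\mu(F_0^{p+q}1_y1_u1_v)$. Since $\sum_u\mathcal D(F,H)=D_{p+1-j,q}(y)$, the main term is $\Sigma_{pq}(y)$.

Second, $K_y$ may merge with a cluster other than $K_0$. Together with $\chi_p\dot\chi_q$, this gives $\Sigma_{qp}(y)$ in the same way.

Third, $K_0$ and $K_y$ may merge. This contributes $\sum_{u,v}W(u-v)\mu_2(F_0^p1_u,F_y^q1_v)$. By (2.3), it equals $(WU_pU_q)(y)$ up to an error of the same form. Summing the errors over $y,u,v$ completes the proof. ∎

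We also need the spatial moments
$$\sigma_k=\beta r^{-\alpha-2k}\sum_x\sum_{i=1}^dx_i^{2k}\,\tau(x),\qquad\text{so that }\sigma_0=d\alpha\rho.$$
Multiply $\dot\tau\le W\tau\tau$ by $x_i^{2k}$, sum, and expand by the multinomial theorem. Odd moments vanish and $W$ is supported in $B_r$. Hence, for $k\ge1$ and $r\ge r_1$,
$$\dot\sigma_k\le(2a-\alpha-2k)\sigma_k+C_k(\sigma_0+\dots+\sigma_{k-1})^2 .$$
If $\rho\le1+\eta$, then $2a-\alpha\le7/4$. In that case,
$$\dot\sigma_k\le-\tfrac14\sigma_k+C_k(\sigma_0+\dots+\sigma_{k-1})^2.\tag{3.4}$$

### 3.2 Weak coupling is stable

**Proposition 3.2.** *For each $N\ge1$ there are $g_1>0$ and $\varepsilon_1\in(0,\eta]$ with the following property. Let $\alpha\in[\alpha_0,\alpha_0+\varepsilon_1]$, $\beta>0$ and $r_0\ge r_1$. Suppose that at scale $r_0$,*
$$g<g_1,\qquad M_3,\dots,M_6,\sigma_1<N.\tag{3.5}$$
*If $|\rho-1|\le\eta$ on $[r_0,R]$, then $\mathcal E_1\le\eta/4$ on $[r_0,R]$.*

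*Proof.* Constants $c,C$ depend only on $N$, $d$ and the norm. They do not depend on the small number $g_0$, which we choose below. We will take $g_1<g_0$. Put $t_0=\log r_0$. On $[r_0,R]$ we have $0.9\le a\le2$, and $\sigma_1\le C$ by (3.4).

**Step 1: moments.** Log-convexity of moments gives $M_3\le M_4$. So $\mathcal E_1,\mathcal E_2\le3M_4g$ by (3.2). Let $I$ be the maximal initial subinterval of $[r_0,R]$ on which
$$g\le g_0\qquad\text{and}\qquad3M_4g\le\eta/4.\tag{3.6}$$
By continuity, it suffices to show that both inequalities are strict on $I$.

On $I$, (3.3) gives
$$\frac d{dt}\log(\chi\zeta^k)\ge(2k+0.9)a\qquad(1\le k\le5).\tag{3.7}$$
Dropping the $D$ terms in (3.1), we obtain for $3\le p\le6$
$$\dot M_p\le-0.9aM_p+a\sum_{j=2}^{p-1}\binom pjM_jM_{p+1-j}.$$
Since $M_2=1$, induction on $p$ gives $M_3,\dots,M_6\le C$ on $I$. For small $g_0$, the second inequality in (3.6) is therefore strict.

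**Step 2: positive source terms.** Let $O_k$ denote any function with $\ell^1$ norm at most $Cg\chi\zeta^k$. Since $\|W\|_\infty=a/(\chi|B_r|)$, Step 1 shows that $\mathrm{err}_k=O_k$ for $k\le3$. Lemma 3.1 becomes
$$\begin{aligned}
\dot U_1&=(2W\tau+a)U_1+O_1,\\
\dot U_2&=(2W\tau+2a)U_2+a\zeta U_1+2WU_1U_1+O_2,\\
\dot D_{11}&=(2W\tau+2a)D_{11}+WU_1U_1+O_2,\\
\dot D_{21}&=(2W\tau+3a)D_{21}+(a\zeta+2WU_1)D_{11}+WU_1U_2+O_3.
\end{aligned}$$
Set $P=U_2-\zeta U_1$ and $Q=D_{21}-\zeta D_{11}$. Using $|\dot\zeta-2a\zeta|\le Cg\zeta$, we find
$$\dot P=(2W\tau+2a)P+2WU_1U_1+O_2,\tag{3.8}$$
$$\dot Q=(2W\tau+3a)Q+2WU_1D_{11}+WU_1P+O_3.\tag{3.9}$$
The function $Q$ controls the flow of $g$, because
$$\mathcal E_2-\mathcal E_1=\frac{\sum_{y\in B_r}Q(y)}{|B_r|\chi^2\zeta}.\tag{3.10}$$

**Step 3: a lower bound on $Q$.** Work in the commutative convolution algebra $\ell^1(\mathbb Z^d)$. The linear parts of (3.8) and (3.9) have propagators
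$$\mathcal U_k(t',t)=\exp\int_{t'}^t(2W\tau+ka),\qquad k=2,3.$$
These satisfy $\mathcal U_k\ge\mathbf 1_{\{0\}}$ pointwise, and $\|\mathcal U_k\|_1=\exp\big((k+2)\int_{t'}^ta\big)$. By (3.7),
$$\|\mathcal U_k(t',t)\|_1\,(\chi\zeta^k)_{t'}\le e^{-(k-1)(t-t')/2}\,(\chi\zeta^k)_t .$$

Put $e_t=g_0+e^{-(t-t_0)/2}$. At time $t_0$ we have $\|P\|_1\le C\chi\zeta^2$ and $\|Q\|_1\le C\chi\zeta^3$. Variation of constants in (3.8) gives, pointwise,
$$P_t\ge2\int_{t_0}^t(WU_1U_1)_{t'}\,dt'-E_t,\qquad\|E_t\|_1\le Ce_t(\chi\zeta^2)_t .$$
Insert this into (3.9), and use $D_{11}\ge0$ and $\|WU_1\|_1=a\zeta$. A second variation of constants gives
$$Q_t\ge2\iint_{t_0\le t''\le t'\le t}(WU_1)_{t'}(WU_1U_1)_{t''}\,dt''dt'-E'_t,\qquad\|E'_t\|_1\le Ce_t(\chi\zeta^3)_t.\tag{3.11}$$

We now locate the mass of the main term. By Cauchy–Schwarz, Markov's inequality and $\sigma_1\le C$,
$$\sum_{y\notin B_{\Lambda r}}U_1(y)\le\big(\chi_3\,\mathbb E|K\setminus B_{\Lambda r}|\big)^{1/2}\le C\chi\zeta/\Lambda .$$
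Fix $\Lambda$ so that at least half of the mass $\chi\zeta$ of $U_1$ lies in $B_{\Lambda r}$. Put $T=\log(3\Lambda+2)$.

Suppose $t\ge t_0+T+1$ and $t',t''\in[t-T-1,t-T]$. The integrand in (3.11) is a convolution of three copies of $U_1$ and two copies of $W$. So at least one eighth of its mass lies in $B_r$, where $r=e^t$. Its total mass is at least $c(\chi\zeta^3)_t$, because $\log\chi$ and $\log\zeta$ have bounded derivatives. Hence
$$\sum_{y\in B_r}Q_t(y)\ge(c-Ce_t)\,(\chi\zeta^3)_t .$$
Now fix $g_0$ small and $T'\ge T+1$ large. By (3.10), there is $c_*>0$ such that on $I$,
$$\mathcal E_2-\mathcal E_1\ge c_*g\qquad\text{whenever }t\ge t_0+T'.\tag{3.12}$$

**Step 4: conclusion.** Take $g_1=\frac12g_0e^{-T'}$ and $\varepsilon_1=\min\{\eta,c_*g_0/2\}$. By (3.3), $\dot g\le g$ on $I$, so $g\le g_0/2$ up to time $t_0+T'$. After that time, (3.3) and (3.12) give
$$\dot g/g\le3\varepsilon_1-5.4\,c_*g,$$
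which is negative when $g\ge g_0/2$. Thus $g\le g_0/2$ throughout $I$, and both inequalities in (3.6) are strict. ∎

### 3.3 Choosing $\beta$

**The starting point.** Let $\beta_0$ be the critical point of $J_{\alpha_0}$. At $(\alpha_0,\beta_0)$, (F2) shows that $M_3,\dots,M_6,\sigma_1$ stay below some $N$, and that $g\to0$. By (3.2), also $\mathcal E_1\to0$. Integrating
$$-\frac d{dt}\chi^{-1}=|W|(1-\mathcal E_1)\tag{3.13}$$
to infinity shows that $\rho\to1$.

Take $g_1,\varepsilon_1$ from Proposition 3.2. Choose $r_0\ge r_1$ so that, at $(\alpha_0,\beta_0)$, condition (3.5) holds and $|\rho-1|<\eta$ for all $r\ge r_0$. By continuity, there is $\varepsilon_2\in(0,\varepsilon_1\wedge\beta_0)$ such that (3.5) and $|\rho(r_0)-1|<\eta$ hold on the rectangle
$$\mathcal R=[\alpha_0,\alpha_0+\varepsilon_2]\times[\beta_-,\beta_+],\qquad\beta_\pm=\beta_0\pm\varepsilon_2 .$$

Let $r$ increase from $r_0$. Call a point of $\mathcal R$ *high* if $\rho$ first leaves $(1-\eta,1+\eta)$ through its upper end. Call it *low* if $\rho$ first leaves through the lower end.

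**Both sets are relatively open.** Before the exit, Proposition 3.2 gives $\mathcal E_1\le\eta/4$. By (3.3), $\dot\rho\ge c$ when $\rho\ge1+\frac34\eta$, and $\dot\rho\le-c$ when $\rho\le1-\frac34\eta$. So a point is high exactly when there is an $R$ with $|\rho-1|<\eta$ on $[r_0,R]$ and $\rho(R)>1+\frac34\eta$. This is an open condition. The same argument applies to low points.

**The point $(\alpha_0,\beta_-)$ is low.** Monotonicity in $\beta$ gives $\rho<1+\eta$ for all $r\ge r_0$. Subcriticality gives $\rho\to0$.

**The point $(\alpha_0,\beta_+)$ is high.** Monotonicity gives $\rho>1-\eta$ for all $r\ge r_0$. Write $\chi^0,\zeta^0$ for the values at $\beta_0$. It suffices to prove $\mathbb E_{\beta_+,r}|K|\ge2\chi^0$ for large $r$.

For $\theta\le\frac12$ and large $r$, we have $J_{\alpha_0,r}\ge c(\theta r)^{-d-\alpha_0}$ on $B_{\theta r}\setminus\{0\}$. Also $\chi^0\asymp r^{\alpha_0}$. So for small fixed $\theta$ and large $r$, the weights $\beta_+J_{\alpha_0,r}$ dominate
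$$\beta_0J_{\alpha_0,r}+\frac{u\,\mathbf 1_{B_{\theta r}}}{\chi^0|B_{\theta r}|},\qquad0\le u\le4 .$$
Suppose that $\chi\le2\chi^0$ along this family. Formula (3.1), now with parameter $u$ and $|W|=1/\chi^0$, gives
$$\partial_u\chi_2\le6\chi_2,\qquad\partial_u\chi_3\le8\chi_3+3\chi_2^2/\chi^0 .$$
Hence $\chi_3\le C\chi^0(\zeta^0)^2=o\big(r^d(\chi^0)^2\big)$ uniformly in $u$, by (F2). Using (3.1) once more, for large $r$,
$$\partial_u\chi\ge\frac{\chi^2-\chi_3/|B_{\theta r}|}{\chi^0}\ge\frac{\chi^0}2 .$$
Then $\chi\ge3\chi^0$ at $u=4$, a contradiction. So $(\alpha_0,\beta_+)$ is high.

**End of the proof.** By openness, there is $\varepsilon>0$ such that $(\alpha,\beta_-)$ is low and $(\alpha,\beta_+)$ is high for every $\alpha\in[\alpha_0,\alpha_0+\varepsilon)$. Fix such an $\alpha$. Since $[\beta_-,\beta_+]$ is connected, some $(\alpha,\beta^*)$ is neither high nor low.

At $\beta^*$ we have $|\rho-1|<\eta$ for all $r\ge r_0$. Thus $\mathbb E_{\beta^*}|K|=\infty$, so $\beta_c\le\beta^*$. By monotonicity, at $\beta_c$ we have
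$$\rho\le1+\eta\qquad\text{for all }r\ge r_0 .$$
Now (3.4) and induction on $k$ show that every $\sigma_k$ is bounded at $\beta_c$. That is,
$$\sum_x\|x\|^{2k}\,\mathbb P_{\beta_c,r}(0\leftrightarrow x)\le C_kr^{2k+\alpha}.$$
Since $\mathbb E_{\beta_c}|K|=\infty$, integrating (3.13) gives $\mathbb E_{\beta_c,r}|K|\succeq r^\alpha$. This proves (CL) for even $p$, and Jensen's inequality gives it for all $p>0$. The estimates (1.1) and (1.2) now follow from [II]. ∎

## 4. Proofs of Theorems B and C

This section is independent of Sections 2 and 3. We use differential inequalities for the magnetization, an idea going back to Aizenman and Barsky [AB]. The main point is that the magnetization decays like a square root whenever it is much larger than $h^b$.

Assume (1.3). Note that $b<\frac12$ and $d_f(1-b)=\alpha$.

### 4.1 Two inequalities for the magnetization

For $u>0$ let $w_u=c_0u^{-\alpha-1}\mathbf 1_{B_u}/|B_u|$, and write $|w_u|=c_0u^{-\alpha-1}$. Choose $c_0>0$ so small that $\int_0^\infty w_u(x)\,du\le\frac12\beta_cJ(x)$ for all $x\ne0$. For $r>0$, let $\mathbb Q_r$ be percolation with weights $\beta_cJ-\int_r^\infty w_u\,du$, with expectation $\mathbb E_r$. Define
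$$m_r(h)=\mathbb E_r[1-e^{-h|K|}],\qquad m(h)=\mathbb E_{\beta_c}[1-e^{-h|K|}],\qquad\bar\tau_r=\frac{\mathbb E_r|K\cap B_r|}{|B_r|},$$
$$s(r)=\int_r^\infty|w_u|\,du=\frac{c_0}\alpha r^{-\alpha},\qquad e(r)=\int_r^\infty|w_u|\,\bar\tau_u\,du .$$
By (F1) and $\bar\tau_r\le1$, we have $\bar\tau_r\le Cr^{\alpha-d}$ for all $r>0$. Hence
$$e(r)\le Cr^{-d}.\tag{4.1}$$

**Lemma 4.1.** *Let $r,h>0$ and $s=s(r)$.*

1. *If $v\ge0$ and $m_r(h+sv)\le v$, then $m(h)\le v$.*
2. $m_r(h)\le h/s+e(r)/h$.

*Proof.* (1) We obtain $\mathbb P_{\beta_c}$ from $\mathbb Q_r$ by adding independent edges of total weight at most $s$ per vertex. Explore $K$ one $\mathbb Q_r$-cluster at a time. This dominates $|K|$ by the total mass of a branching process. Its individuals have independent masses distributed as $|K|$ under $\mathbb Q_r$, and an individual of mass $n$ has Poisson$(sn)$ children.

Let $T_k$ be the mass of the first $k$ generations, and $v_k=\mathbb E[1-e^{-hT_k}]$. Then $v_0=0$ and $v_{k+1}=m_r(h+sv_k)$. By induction $v_k\le v$ for all $k$, so $m(h)\le v$.

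(2) We first replace $\beta_c$ by $\beta\in[\beta_c/2,\beta_c)$ in the definition of $\mathbb Q_r$, so that (R) applies. The claim then follows by letting $\beta\uparrow\beta_c$, since $m_r(h)$ is left-continuous in $\beta$ and $e(r)$ is increasing in $\beta$.

Put $f(n)=1-e^{-hn}$ and
$$\Phi_r(h)=\int_0^hm_r(x)\,dx=h-\mathbb E_r\frac{f(|K|)}{|K|}.$$
For bounded $\varphi$, (R) and translation invariance give
$$\partial_r\mathbb E_r\varphi(|K|)=\sum_yw_r(y)\,\mathbb E_r\Big[|K_0|\big(\varphi(|K_0|+|K_y|)-\varphi(|K_0|)\big)\mathbf 1(0\nleftrightarrow y)\Big].$$
Take $\varphi(n)=f(n)/n$ and symmetrize in $0$ and $y$. Since $f(n)+f(n')-f(n+n')=f(n)f(n')$,
$$\partial_r\Phi_r(h)=\frac12\sum_yw_r(y)\,\mathbb E_r\big[f(|K_0|)f(|K_y|)\mathbf 1(0\nleftrightarrow y)\big]\ge\frac{|w_r|}2\big(m_r(h)^2-\bar\tau_r\big).$$
The last step uses Harris's inequality and $f\le1$.

Let $v=h/s(r)$, and abbreviate $m_u=m_u(vs(u))$. For $u\ge r$,
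$$\frac d{du}\Phi_u(vs(u))\ge\frac{|w_u|}2\big(m_u^2-2vm_u-\bar\tau_u\big)\ge-\frac{|w_u|}2\big(v^2+\bar\tau_u\big).$$
Also $\Phi_u(vs(u))\le vs(u)\to0$ as $u\to\infty$. Integrating over $[r,\infty)$ gives $2\Phi_r(h)\le h^2/s+e(r)$. Concavity of $m_r$ gives $2\Phi_r(h)\ge h\,m_r(h)$, which proves (2). ∎

**Lemma 4.2.** *Let $h>0$ and $0<\theta\le\frac14$. Define $r=r(h)$ by $s(r)=h/(2m(h))$. If $s(r)e(r)\le\theta^3h^2/4$, then*
$$m(\theta^2h/2)\le4\theta\,m(h).$$

*Proof.* Write $s=s(r)$. The function $q(x)=s\,m_r(x)/x$ is convex, because $(1-e^{-xn})/x=\int_0^ne^{-xu}du$. The choice of $r$ gives $q(h)\le\frac12$. Lemma 4.1(2) gives $q(\theta h)\le1+\theta/4$.

We have $2\theta h=(1-p)\theta h+ph$ with $p=\theta/(1-\theta)\ge\theta$. Therefore
$$q(2\theta h)\le(1-p)(1+\theta/4)+p/2\le1-\theta/4 .$$
Set $v=(1-\theta/4)\,2\theta h/s$. Then $m_r(2\theta h)\le v$ and $2\theta h=\theta^2h/2+sv$. Lemma 4.1(1) gives
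$$m(\theta^2h/2)\le v\le2\theta h/s=4\theta m(h).\qquad∎$$

### 4.2 Proof of Theorem B

Since $b<\frac12$, we can fix $\theta\le\frac14$ such that $\gamma=\theta^2/2$ satisfies $4\theta\le\gamma^b$. Put $z(h)=m(h)/h^b$.

For $r=r(h)$ we have $s(r)=h^{2\alpha/(d+\alpha)}/(2z(h))$. By (4.1),
$$s(r)e(r)\le Cs(r)^{(d+\alpha)/\alpha}\le Ch^2z(h)^{-(d+\alpha)/\alpha}.$$
So there is a constant $z_0$ such that Lemma 4.2 applies whenever $z(h)\ge z_0$. In that case it gives $z(\gamma h)\le z(h)$. If instead $z(h)<z_0$, monotonicity of $m$ gives $z(\gamma h)\le\gamma^{-b}z_0$.

By induction, $z(\gamma^k)\le\max\{z(1),\gamma^{-b}z_0\}$ for all $k\ge0$. Hence $m(h)\le Ch^b$ for $h\le1$, and
$$\mathbb P_{\beta_c}(|K|\ge n)\le\frac{m(1/n)}{1-e^{-1}}\le Cn^{-b}.\qquad∎$$

### 4.3 Proof of Theorem C

Let $r\ge1$. Suppose that $Y\ge0$ is stochastically dominated by $|K\cap B_r|$ under $\mathbb P_{\beta_c}$, and that $\mathbb EY\ge\nu r^\alpha$ for some $\nu\in(0,1]$. We claim that
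$$\mathbb P\big(Y\ge c\,\nu^{d_f/\alpha}r^{d_f}\big)\ge c\,\nu^2r^{\alpha-d_f}.\tag{4.2}$$
Theorem B gives $\mathbb E[Y\wedge x]\le Cx^{\alpha/d_f}$ for all $x>0$. For $x=c\nu^{d_f/\alpha}r^{d_f}$ with $c$ small, it follows that $\mathbb E[Y;Y\ge x]\ge\nu r^\alpha/2$. By (F1), $\mathbb EY^2\le Cr^{\alpha+d_f}$. Cauchy–Schwarz now gives (4.2).

**(a) implies (b) and (c).** Apply (4.2) to $Y=|K\cap B_r|$. Since $r^{\alpha-d_f}=(r^{d_f})^{-b}$, this gives both lower bounds. The upper bounds are Theorem B and (F1).

**Each of (c) and (d) implies (a).** Take $p=1$ in (c), or sum (d) over $B_r$.

**(b) implies (d).** By (b), $m(h)\asymp h^b$ for $h\le1$. Since $2b<1$, we can fix $\theta$ so small that $m(\theta^2h/2)>4\theta m(h)$ for all $h\le1$. Lemma 4.2 then forces $s(r)e(r)>\theta^3h^2/4$ at $r=r(h)$.

The function $r(h)$ is continuous and of order $h^{-1/d_f}$. Hence $e(r)\ge cr^{-d}$ for all large $r$.

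Let $y(u)=\mathbb E_u|K\cap B_u|$. It is increasing, and at most $Cu^\alpha$ for $u\ge1$. Splitting the integral defining $e(r)$ at $\Lambda r$ gives
$$cr^{-d}\le e(r)\le Cr^{-d-\alpha}y(\Lambda r)+C(\Lambda r)^{-d}.$$
Taking $\Lambda$ large shows that $y(r)\succeq r^\alpha$.

Now let $r=\|x\|$ be large. Apply (4.2) to $|K\cap B_r|$ under $\mathbb Q_r$, and use Harris's inequality. With $\mathbb Q_r$-probability at least $cr^{2(\alpha-d_f)}=cr^{\alpha-d}$, both $K_0\cap B_r$ and $K_x\cap(x+B_r)$ have at least $cr^{d_f}$ vertices.

In passing from $\mathbb Q_r$ to $\mathbb P_{\beta_c}$, each pair at distance at most $3r$ receives an independent edge of weight at least $cr^{-d-\alpha}=cr^{-2d_f}$. So if the two clusters are distinct, they are joined with probability bounded below. This proves (d) for large $x$. The finitely many remaining $x$ are covered by $J(x)>0$. ∎

### 4.4 Proof of Corollary D

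The upper bound is Theorem B. For the lower bound we use the averaging argument of [BB]. By [DT], every finite set $V\ni0$ satisfies
$$\sum_{x\in V,\,y\notin V}\beta_cJ(y-x)\,\mathbb P_{\beta_c}(0\leftrightarrow x)\ge1 .$$
Sum this over $V=[-k,k]^2$ for $1\le k\le N$, and use $\sum_{\|y\|_\infty\ge j}J(y)\le C/j$. For $N\ge2$ this gives
$$N\le C\log N\;\mathbb E_{\beta_c}|K\cap[-N,N]^2|.$$
So (4.2) applies with $\nu\asymp1/\log r$ and $d_f=3/2$. It yields
$$\mathbb P_{\beta_c}\big(|K|\ge c(r/\log r)^{3/2}\big)\ge c\,r^{-1/2}(\log r)^{-2}.$$
Taking $r$ to be a large multiple of $n^{2/3}\log n$ completes the proof. ∎
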